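\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{palatino}
\usepackage[colorlinks=false]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tG}{\widetilde\Gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}

\begin{document}

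\title{The Trace Conjecture for\\ Exact Two-Dimensional Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trace conjecture and the Kadison--Kaplansky conjecture have recently been disproved by constructions based on expanders. We prove that both hold for every exact group of cohomological dimension at most two. More generally, we show that the $\gamma$-element of an exact two-dimensional group preserves the pairing of $K$-theory with invariant traces, for arbitrary coefficients. This applies to $SL_3(\mathbb{Q}_p)$ and its lattices, where strong property (T) obstructs the known approaches to the Baum--Connes conjecture with coefficients. We deduce the trace conjecture for all extensions with a-T-menable kernel and exact two-dimensional quotient, a statement which is false without exactness, and for all subgroups of $GL_3$ over a global function field. The proof couples a $K$-theory class to a weak random magnetic field, and uses no homotopy from $\gamma$ to $1$.
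\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable discrete group, and let $A$ be a separable $\Gamma$-$C^\ast$-algebra with a $\Gamma$-invariant tracial state $\tau$. We also write $\tau$ for the induced trace on the reduced crossed product $A\rtimes_r\Gamma$ and on its $K_0$-group.

The Baum--Connes conjecture with coefficients \cite{BCH94} predicts that the assembly map
\[
\mu^\Gamma_A\colon K^{\mathrm{top}}_\ast(\Gamma;A)\to K_\ast(A\rtimes_r\Gamma)
\]
is bijective. The best known applications of its surjectivity go through the equality
\begin{equation}\label{eq_range}
\tau\bigl(K_0(A\rtimes_r\Gamma)\bigr)=\tau\bigl(\im\mu^\Gamma_A\bigr).
\end{equation}
For $A=\mathbb{C}$, L\"uck \cite[Theorem 0.3]{Luc02} proved that the right-hand side lies in the subring $\Lambda^\Gamma$ of $\mathbb{Q}$ generated by the inverses of the orders of the finite subgroups of $\Gamma$. The \emph{trace conjecture} asserts that $\tau(K_0(C^\ast_r(\Gamma)))\subset\Lambda^\Gamma$. For torsion-free $\Gamma$ it implies the \emph{Kadison--Kaplansky conjecture}, that $0$ and $1$ are the only idempotents in $C^\ast_r(\Gamma)$. The main known results are as follows.
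\begin{itemize}
\item \eqref{eq_range} holds for all $A$ if $\Gamma$ acts properly on a tree (Pimsner and Voiculescu \cite{PV82}, Pimsner \cite{Pim86}), or more generally if $\Gamma$ is a-T-menable (Higson and Kasparov \cite{HK01}).
\item \eqref{eq_range} holds for all $A$ if $\Gamma$ is word-hyperbolic (Lafforgue \cite{Laf12}).
\item \eqref{eq_range} holds for $A=\mathbb{C}$ and many groups with the rapid decay property, such as co-compact lattices in $SL_3(\mathbb{Q}_p)$ (Lafforgue \cite{Laf02}).
\item Both conjectures are false in general (OpenAI \cite{OAI26a}, \cite{OAI26b}). In fact every number in $(0,1)$ is the trace of a projection in some $C^\ast_r(\Gamma)$ (Yu \cite{Yu26}).
\end{itemize}
The positive results in this list come from the surjectivity of $\mu^\Gamma_A$. There are also direct arguments for the trace, due to Schick \cite{Sch01} for groups acting on trees and to Puschnigg \cite{Pus02} for hyperbolic groups. For groups with a two-dimensional classifying space the assembly map was made explicit by Bettaieb, Matthey and Valette \cite{BMV05}, but to our knowledge no general theorem on the range of the trace was available beyond dimension one.

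The counterexamples are built from expanders, so it is natural to ask what remains true for exact groups. An exact group has a $\gamma$-element \cite{Tu05}, and the image of $\mu^\Gamma_A$ is the range of the idempotent by which $\gamma$ acts on $K_\ast(A\rtimes_r\Gamma)$. When $\underline{E}\Gamma$ has a co-compact model, Nishikawa's direct splitting method \cite{Nis19} gives an explicit left inverse $\nu$ of $\mu^\Gamma_A$ with $\mu^\Gamma_A\circ\nu=\gamma$. The difficulty is to show that $\gamma$ acts as the identity. This is usually done by deforming $\gamma$ to $1$ through representations which are unitary or grow slowly. Lafforgue \cite{Laf08}, \cite{Laf10} showed that strong property (T) defeats these methods for general coefficients, already for co-compact lattices in $SL_3(\mathbb{Q}_p)$.

In this article we show that, in dimension two, $\gamma$ preserves traces whether or not such a deformation exists. Let $G$ be a countable discrete group, or more generally a second countable, unimodular, totally disconnected, locally compact group. We say that {\bf $G$ is two-dimensional} if it acts with compact open stabilizers on an acyclic $2$-complex (see Definition \ref{def_two}). We assume neither co-compactness nor any curvature condition. Our main results are the following.

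\begin{theorem*} (See Theorem \ref{thm_gamma}) Let $G$ be an exact two-dimensional group, with $\gamma$-element $\gamma$, and let $\Gamma\to G$ be any homomorphism. Then, for any $A$ and $\tau$,
\[
\tau(\gamma\cdot\kappa)=\tau(\kappa)\quad\text{for all $\kappa\in K_0(A\rtimes_r\Gamma)$.}
\]
\end{theorem*}

\begin{theorem*} (See Theorem \ref{thm_range}) Let $\Gamma$ be a discrete subgroup of a finite product of exact two-dimensional groups. Then \eqref{eq_range} holds for any $A$ and $\tau$.
\end{theorem*}

\begin{corollary*} (See Corollary \ref{cor_KK}) Let $\Gamma$ be an exact group of cohomological dimension at most two. Then $\tau(K_0(C^\ast_r(\Gamma)))=\mathbb{Z}$, and the Kadison--Kaplansky conjecture holds for $\Gamma$.
\end{corollary*}

\begin{corollary*} (See Corollary \ref{cor_ext}) Let $N$ be an a-T-menable normal subgroup of $\Gamma$. Suppose that $\Gamma/N$ is exact and two-dimensional, or that it embeds in $GL_3(k)$ for a global function field $k$. Then the trace conjecture holds for $\Gamma$.
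\end{corollary*}

Exactness cannot be removed from the last statement, because the groups in \cite{Yu26} are semidirect products of an abelian group by a group of cohomological dimension two (see Remark \ref{rem_sharp}). We emphasize that our results concern traces. We do not prove that $\mu^\Gamma_A$ is surjective, and we do not settle the trace conjecture for exact groups of higher dimension.

Here is the idea of the proof. The class $\kappa-\gamma\cdot\kappa$ vanishes once the coefficients are tensored with $C(Z)$ for a suitable compact convex $G$-space $Z$. A null-homotopy expresses its trace as the divergence of a current on the edges of the $2$-complex. Stokes' theorem would show that the trace is zero, if the differential of this current were the boundary of a closed form with values in $2$-chains. There is an obvious candidate for that form: expand everything as a sum over loops, and replace each loop by its filling. But exponentially many loops may enclose a given face from far away, and there is no reason for the series to converge. We therefore put a small independent random magnetic flux through each face. Exactness ensures that invertible operators stay invertible. Averaging over the flux multiplies each loop by a factor which is exponentially small in its area, and the troublesome loops have area much larger than their length. The Stokes argument then goes through, and the field is switched off at the end.

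Several ingredients come from earlier work. The passage to a compact convex amenable space is due to Higson \cite{Hig00}, and we rely on theorems of Tu \cite{Tu99} and of Meyer and Nest \cite{MN06}. Twisting by connections of small curvature was applied to the injectivity of assembly by Hanke and Schick \cite{HS08}; for the role of exactness there, see \cite{ABES21}. The group extension in Section \ref{sec_mag} is a version of the Magnus embedding \cite{Mag39}. The identities in Lemma \ref{lem_descent} are analogous to the descent equations of Kitaev and of Kapustin and Spodyneiko \cite{KS20} for lattice systems in Euclidean space. The decay of the averaged holonomy is the area law of lattice gauge theory \cite{Wil74}. The new step is to use this decay to construct traces with subexponential bounds (Proposition \ref{prop_estimate}).

\section{Two-dimensional Groups}\label{sec_two}

In what follows, $G$ is a second countable, unimodular, totally disconnected, locally compact group. We fix a Haar measure and write $|\Omega|$ for the measure of $\Omega\subset G$. For Corollary \ref{cor_KK} it is enough to think of $G=\Gamma$ with the counting measure.

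\begin{definition}\label{def_two} The group $G$ is \emph{two-dimensional} if it acts cellularly on a CW-complex $X$ of dimension at most two such that
\begin{enumerate}[(i)]
\item $X$ has the integral homology of a point;
\item the stabilizer $G_s$ of each cell $s$ is compact and open, and fixes $s$ pointwise.
\end{enumerate}
\end{definition}

\begin{definition}\label{def_exact} The group $G$ is \emph{exact} if it acts amenably on a non-empty compact metrizable space $Z$.
\end{definition}

Amenability of the action means (see \cite[Section 2]{AD02}) that for any compact $F\subset G$ and $\delta>0$, there is a non-negative $\zeta\in C_c(Z\times G)$ such that for all $\xi\in Z$ and $g\in F$,
\begin{equation}\label{eq_amen}
\int_G\zeta(\xi,y)^2\,dy=1,\qquad \int_G|\zeta(g^{-1}\xi,g^{-1}y)-\zeta(\xi,y)|^2\,dy\leq\delta .
\end{equation}
For a countable group, Definition \ref{def_exact} is equivalent to exactness of the reduced $C^\ast$-algebra \cite{Oza00}, \cite{AD02}. Linear groups \cite{GHW05} and groups of finite asymptotic dimension \cite{HR00} are exact. The following groups are two-dimensional.
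\begin{itemize}
\item Any countable group acting with finite stabilizers on an acyclic simplicial $2$-complex. For $X$ we take the barycentric subdivision.
\item Any countable group $\Gamma$ of cohomological dimension at most two. Indeed, the $1$-cycles of a Cayley graph form a countably generated projective $\mathbb{Z}\Gamma$-module. By the Eilenberg swindle, this module becomes free if we add countably many loops at each vertex. We obtain $X$ by attaching free orbits of $2$-cells along a basis.
\item The group of rational points of a semisimple group of relative rank at most two over a non-archimedean local field. For $X$ we take the barycentric subdivision of the Bruhat--Tits building. Such a group is exact, since a minimal parabolic subgroup is amenable and co-compact.
\end{itemize}

Until the end of Section \ref{sec_vanish}, we assume that $G$ is exact and two-dimensional, and we fix $X$ and a vertex $o$. Let $X_0,X_1,X_2$ be the sets of vertices, edges and faces. We orient the cells $G$-invariantly, so that we have an exact sequence of integral chain groups
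\[
0\to C_2\xrightarrow{\ \partial\ }C_1\xrightarrow{\ \partial\ }C_0\to\mathbb{Z}\to0 .
\]
Thus every $1$-cycle is the boundary of a unique $2$-chain, called its \emph{filling}. We write $m(s)$ for the coefficient of a cell $s$ in a chain $m$, and $\|m\|_1=\sum_s|m(s)|$.

A set of cells, or a subcomplex, is \emph{cofinite} if it is a finite union of $G$-orbits of cells. Let $Y$ be a cofinite subcomplex. Declare a face $\sigma$ of $Y$ to be adjacent to the edges $e$ with $(\partial\sigma)(e)\neq0$, and an edge of $Y$ to be adjacent to its endpoints. This makes the set of cells of $Y$ into a graph, with a $G$-invariant distance $d_Y$ which may take the value $\infty$. There are finitely many orbits of adjacent pairs, and stabilizers are compact and open. Hence the valence of this graph is bounded by some $\Delta\geq2$.

The next lemma says that the area needed to enclose a face from far away is superlinear in the distance.

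\begin{lemma}\label{lem_area} Let $\sigma$ be a face of a cofinite subcomplex $Y$. For an integer $r$, let $\mathsf{a}(r)$ be the infimum of $\#\supp m$ over all $m\in C_2$ supported in $Y$ such that $m(\sigma)\neq0$ and $d_Y(e,\sigma)>r$ for every $e\in\supp\partial m$. Then $\mathsf{a}(r)/r\to\infty$ as $r\to\infty$.
\end{lemma}
\begin{proof} Fix $\ell\geq1$. The connected subgraphs of the $1$-skeleton of $Y$ with at most $\ell$ edges fall into finitely many $G$-orbits. The cycles carried by one such subgraph form a finitely generated group, so their fillings involve only finitely many faces. Hence there is an integer $R\geq0$ with the following property. If a cycle has connected support with at most $\ell$ edges, and its filling involves $\sigma$, then each of its edges $e$ satisfies $d_Y(e,\sigma)\leq R$ or $d_Y(e,\sigma)=\infty$.

Let $m$ be as in the statement. For $0\leq j<r$, let $m_j$ be the restriction of $m$ to the faces at distance at most $j$ from $\sigma$. An edge $e$ in the support of $\partial m_j$ is adjacent to a face in the support of $m_j$, so $d_Y(e,\sigma)\leq j+1\leq r$. Therefore $(\partial m)(e)=0$, so $e$ also lies in the support of $\partial(m-m_j)$, and $d_Y(e,\sigma)\geq j$. Thus
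\begin{equation}\label{eq_shell}
d_Y(e,\sigma)\in\{j,j+1\}\quad\text{for all $e\in\supp\partial m_j$.}
\end{equation}
Split $\partial m_j$ into cycles according to the connected components of its support. Their fillings add up to $m_j$, so one of them involves $\sigma$. If $j>R$, it follows that $\partial m_j$ has more than $\ell$ edges. By \eqref{eq_shell}, each edge occurs for at most two values of $j$. All these edges are adjacent to faces in the support of $m$, so
\[
\Delta\cdot\#\supp m\geq \ell\,(r-1-R)/2 .
\]
Hence $\liminf\mathsf{a}(r)/r\geq\ell/(2\Delta)$, and $\ell$ was arbitrary.
\end{proof}

We shall also need the mass transport principle in the following form.

\begin{lemma}\label{lem_mass} Let $f$ be a $G$-invariant function on $X_i\times X_j$ which is supported on finitely many orbits. Then
\[
\sum_{s\in G\backslash X_i}\frac1{|G_s|}\sum_{s'\in X_j}f(s,s')=\sum_{s'\in G\backslash X_j}\frac1{|G_{s'}|}\sum_{s\in X_i}f(s,s') .
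\]
\end{lemma}
\begin{proof} The orbit of a pair $(s,s')$ contributes $f(s,s')/|G_s\cap G_{s'}|$ to each side. By unimodularity, this number does not depend on the representative of the orbit.
\end{proof}

\section{Magnetic Deformations}\label{sec_mag}

We fix a homomorphism $\Gamma\to G$, which we suppress from the notation. In this section and the next, $A$ is unital.

The group $\Gamma$ acts on the algebra $C_b(G,A)$ of bounded continuous functions by $(g\cdot f)(x)=g(f(xg))$. Let
\[
\cB=C_b(G,A)\rtimes_r\Gamma ,
\]
with canonical unitaries $\lambda_g$. Using constant functions, we regard $A\rtimes_r\Gamma$ as a subalgebra of $\cB$. For positive $b\in\cB$, with coefficient $b_1$ at the identity of $\Gamma$, put
\[
\Tr(b)=\int_G\tau(b_1(x))\,dx .
\]
Since $\tau$ is an invariant trace and the Haar measure is right invariant, we have $\Tr(b^\ast b)=\Tr(bb^\ast)$ for all $b$. So $\Tr$ is a tracial weight. Its ideal of definition contains the indicator function $1_\Omega$ of any compact open $\Omega\subset G$, and
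\begin{equation}\label{eq_holder}
|\Tr(b\,1_\Omega\,b')|\leq|\Omega|\,\|b\|\,\|b'\|\quad\text{for $b,b'\in\cB$.}
\end{equation}

To keep track of paths in $X$, we use the group
\[
\tG=\{(g,c)\in\Gamma\times C_1 : \partial c=go-o\},\qquad (g,c)(g',c')=(gg',c+gc').
\]
It surjects onto $\Gamma$, and the kernel consists of the elements $(1,\partial m)$ with $m\in C_2$. Let $\cA$ be the algebraic crossed product of $C_b(G,A)$ by $\tG$, which acts through $\Gamma$. Its elements are finite sums $a=\sum a_{(g,c)}\cdot(g,c)$. We put $\|a\|_1=\sum\|a_{(g,c)}\|$, and we abbreviate $a_{(1,\partial m)}$ to $a_m$.

A \emph{connection} is a real $1$-cochain $\alpha$ on $X$, and its \emph{flux} is the $2$-cochain $\theta=\alpha\circ\partial$. Since $\partial$ is injective on $C_2$, every real $2$-cochain is the flux of a connection. Each connection defines a unital homomorphism
\[
\pi_\alpha\colon\cA\to\cB,\qquad \pi_\alpha\bigl(f\cdot(g,c)\bigr)=f\chi_c\lambda_g,\quad\text{where }\chi_c(x)=e^{i\alpha(xc)} .
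\]
The elements of $\cA$ with compactly supported coefficients form an ideal. For $a$ in this ideal,
\begin{equation}\label{eq_loops}
\Tr\pi_\alpha(a)=\sum_{m\in C_2}\int_G\tau(a_m(x))\,e^{i\theta(xm)}\,dx .
\end{equation}
This depends only on $\theta$, and it is a trigonometric polynomial in finitely many of the variables $\theta(\sigma)$.

Left translation of coefficients, $(y\cdot f)(x)=f(y^{-1}x)$, gives actions of $G$ on $\cA$ and on $\cB$. The weight $\Tr$ is invariant, and $y\cdot\pi_\alpha(a)=\pi_{y\alpha}(y\cdot a)$.

A connection with small flux need not be small. Exactness shows that it nevertheless has little effect on norms.

\begin{lemma}\label{lem_local} Let $F\subset\tG$ be finite and let $\delta>0$. There are a cofinite set $\Sigma$ of faces and $\varepsilon>0$ such that
\[
\|\pi_\alpha(a)\|\leq\|\pi_0(a)\|+\delta\|a\|_1
\]
whenever $a\in\cA$ is supported in $F$ and the flux of $\alpha$ satisfies $|\theta(\sigma)|\leq\varepsilon$ for all $\sigma\in\Sigma$.
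\end{lemma}
\begin{proof} Take $\zeta$ as in \eqref{eq_amen} for the image of $F$ in $G$, fix $\xi_0\in Z$, and put $h_y(x)=\zeta(x^{-1}\xi_0,x^{-1}y)$. There is a compact open $\Omega\subset G$ such that each $h_y$ is supported in $y\Omega$. For $x\in G$ and $(g,c)\in F$ we have
\[
\int_Gh_y(x)^2\,dy=1,\qquad 1-\delta/2\leq\int_Gh_y(x)h_y(xg)\,dy\leq1 .
\]
Let $b=\pi_\alpha(a)$. Form the weak integral $b'=\int_Gh_ybh_y\,dy$ in the faithful regular representation of $\cB$ obtained from the evaluations at the points of $G$ and a faithful representation of $A$. The second formula gives $\|b-b'\|\leq\delta\|a\|_1/2$. The first formula and the Cauchy--Schwarz inequality give
\[
\|b'\|\leq\sup_{y\in G}\|1_{y\Omega}\,b\,1_{y\Omega}\| .
\]

For $x\in\Omega$, choose $c_x\in C_1$ with $\partial c_x=xo-o$, depending only on the vertex $xo$. If $(g,c)\in F$ and $x,xg\in\Omega$, then $c_x+xc-c_{xg}$ is a cycle. Only finitely many cycles arise in this way. Choose $\Sigma$ and $\varepsilon$ so that each of their fillings $m$ is supported in $\Sigma$ and satisfies $\varepsilon\|m\|_1\leq\delta/2$.

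Given $y$, define a function $V$ on $G$ by $V(yx)=e^{i\alpha(yc_x)}$ for $x\in\Omega$, and $V=0$ outside $y\Omega$. The term of $VbV^\ast$ indexed by $(g,c)$ is the corresponding term of $1_{y\Omega}\pi_0(a)1_{y\Omega}$, multiplied at the point $yx$ by
\[
e^{i\alpha(y(c_x+xc-c_{xg}))}=e^{i\theta(ym)} .
\]
This number is within $\delta/2$ of $1$. Hence
\[
\|1_{y\Omega}\,b\,1_{y\Omega}\|=\|VbV^\ast\|\leq\|\pi_0(a)\|+\delta\|a\|_1/2 .\qedhere
\]
\end{proof}

\section{Winding Traces and the Area Law}\label{sec_wind}

Fix a cofinite set $\Sigma$ of faces, a number $\varepsilon>0$, and a smooth probability density $\rho$ on $\mathbb{R}$ supported in $[-\varepsilon,\varepsilon]$. Call a connection \emph{admissible} if its flux satisfies $|\theta(\sigma)|\leq\varepsilon$ for all $\sigma\in\Sigma$. For $a\in\cA$, put
\[
\|a\|_\ast=\sup\{\|\pi_\alpha(a)\| : \text{$\alpha$ is admissible}\}\leq\|a\|_1 .
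\]

We now choose the flux at random. The variables $\theta(\sigma)$ are independent. They have density $\rho$ for $\sigma\in\Sigma$, and are uniformly distributed in $[0,2\pi]$ for $\sigma\notin\Sigma$. This law is $G$-invariant, and we write $\EE$ for the expectation. Let $\hat\rho(n)=\int\rho(s)e^{ins}ds$. For $m\in C_2$ we have
\[
\varphi(m):=\EE\,e^{i\theta(m)}=
\begin{cases}
\prod_{\sigma}\hat\rho(m(\sigma))&\text{if $\supp m\subset\Sigma$,}\\
0&\text{otherwise.}
\end{cases}
\]
Put $q=\sup\{|\hat\rho(n)| : n\in\mathbb{Z},\ n\neq0\}$. Each $|\hat\rho(n)|$ with $n\neq0$ is less than $1$, and these numbers tend to zero, so $q<1$. Integration by parts gives
\begin{equation}\label{eq_parts}
n\hat\rho(n)=\int i\rho'(s)e^{ins}\,ds .
\end{equation}
Writing $C_\rho=\int|\rho'|$, we obtain the area law
\begin{equation}\label{eq_arealaw}
\|m\|_1\,|\varphi(m)|\leq C_\rho\,n\,q^{n-1},\quad\text{where $n=\#\supp m\geq1$.}
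\end{equation}

\begin{definition} The \emph{winding trace} at a face $\sigma$ is the linear functional on $\cA$ given by
\[
T_\sigma(a)=\sum_{m\in C_2}\varphi(m)\int_G\tau(a_m(x))\,(xm)(\sigma)\,dx .
\]
\end{definition}

The integer $(xm)(\sigma)$ is the winding number of the cycle $x\partial m$ around $\sigma$. As a function of $x$ it has compact support, and
\begin{equation}\label{eq_wind}
\int_G|(xm)(\sigma)|\,dx\leq|G_\sigma|\,\|m\|_1 .
\end{equation}
So $T_\sigma$ is well-defined. It vanishes unless $\sigma\in\Sigma$, and $T_{y\sigma}(y\cdot a)=T_\sigma(a)$ for $y\in G$.

\begin{lemma}\label{lem_trace} We have $T_\sigma(aa')=T_\sigma(a'a)$ for all $a,a'\in\cA$.
\end{lemma}
\begin{proof} It is enough to take $a=f\cdot(g,c)$ and $a'=f'\cdot(g^{-1},c')$. Write $c+gc'=\partial m$. Then $c'+g^{-1}c=\partial(g^{-1}m)$ and $\varphi(g^{-1}m)=\varphi(m)$, so
\begin{align*}
T_\sigma(aa')&=\varphi(m)\int_G\tau\bigl(f(x)\,g(f'(xg))\bigr)\,(xm)(\sigma)\,dx,\\
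T_\sigma(a'a)&=\varphi(m)\int_G\tau\bigl(f'(x)\,g^{-1}(f(xg^{-1}))\bigr)\,(xg^{-1}m)(\sigma)\,dx .
\end{align*}
Replace $x$ by $xg$ in the second integral, and use that $\tau$ is an invariant trace.
\end{proof}

The following estimate is the heart of the paper.

\begin{proposition}\label{prop_estimate} Let $\sigma$ be a face, let $F\subset\tG$ be finite, and let $M\geq1$ and $\eta>0$. There is a constant $C$ such that
\[
|T_\sigma(a_1a_2\cdots a_k)|\leq Ce^{\eta k}\prod_{j=1}^k\|a_j\|_\ast+Ce^{-k}
\]
for all $k\geq1$ and all $a_1,\dots,a_k\in\cA$ supported in $F$ with $\|a_j\|_1\leq M$.
\end{proposition}
\begin{proof} We may assume that $\sigma\in\Sigma$. Since $X$ is connected, there are a cofinite subcomplex $Y$ containing $\Sigma$ and $o$, and an integer $r_0$, such that for each $(g,c)\in F$, all edges of $c$ lie in $Y$ within distance $r_0$ of $o$. For an integer $r\geq0$, let
\[
\Omega=\{x\in G : d_Y(xo,\sigma)\leq r\},\qquad P=1_\Omega,\qquad Q=1-P .
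\]
The set $\Omega$ is compact and open, and $|\Omega|\leq|G_o|\Delta^{r+1}$. We decompose the product according to the first visit to $\Omega$:
\[
a_1\cdots a_k=\sum_{j=0}^{k-1}b^{(j)}+b,
\]
where
\[
b^{(j)}=(Qa_1)\cdots(Qa_j)\,P\,a_{j+1}\cdots a_k,\qquad b=(Qa_1)\cdots(Qa_k).
\]

We first estimate the terms $b^{(j)}$, which have compactly supported coefficients. Let $\nu_\sigma$ be the complex measure obtained from the law of $\theta$ by replacing the density $\rho$ of the single variable $\theta(\sigma)$ with $i\rho'$. It has total variation $C_\rho$, and it is carried by fluxes of admissible connections. By \eqref{eq_parts}, we have $\int e^{i\theta(xm)}d\nu_\sigma(\theta)=(xm)(\sigma)\varphi(m)$. Thus \eqref{eq_loops} gives
\[
T_\sigma(b^{(j)})=\int\Tr\pi_\alpha(b^{(j)})\,d\nu_\sigma(\theta),
\]
and then \eqref{eq_holder} gives
\begin{equation}\label{eq_near}
\sum_{j=0}^{k-1}|T_\sigma(b^{(j)})|\leq k\,C_\rho\,|G_o|\,\Delta^{r+1}\prod_{j=1}^k\|a_j\|_\ast .
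\end{equation}

Next we estimate $b$. Suppose that $b_m(x)\neq0$. Then we can write $(1,\partial m)=(g_1,c_1)\cdots(g_k,c_k)$, with factors in $F$, in such a way that none of the points $x_j=xg_1\cdots g_j$, for $0\leq j<k$, lies in $\Omega$. Since
\[
\partial(xm)=x_0c_1+x_1c_2+\dots+x_{k-1}c_k ,
\]
all edges of $\partial(xm)$ are at distance more than $r-r_0$ from $\sigma$. If in addition $\varphi(m)\,(xm)(\sigma)\neq0$, then $xm$ is supported in $Y$ and involves $\sigma$. So only chains $m$ with $\#\supp m\geq\mathsf{a}(r-r_0)$ contribute to $T_\sigma(b)$. Using $\|b\|_1\leq M^k$, \eqref{eq_wind} and \eqref{eq_arealaw}, we get
\begin{equation}\label{eq_far}
|T_\sigma(b)|\leq M^k\,|G_\sigma|\,C_\rho\sup_{n\geq\mathsf{a}(r-r_0)}n\,q^{n-1},
\end{equation}
where an empty supremum is zero.

Finally, choose $\eta'>0$ with $\Delta^{\eta'}\leq e^{\eta/2}$, and take $r=\lfloor\eta'k\rfloor$. Then \eqref{eq_near} is at most a constant times $e^{\eta k}\prod\|a_j\|_\ast$. By Lemma \ref{lem_area}, we have $\mathsf{a}(r-r_0)/k\to\infty$, so \eqref{eq_far} decays faster than any exponential in $k$.
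\end{proof}

\section{A Vanishing Theorem for the Trace}\label{sec_vanish}

By a \emph{convex $G$-space} we mean a non-empty, metrizable, compact convex subset $Z$ of a locally convex space, with a continuous affine action of $G$. We let $\Gamma$ act diagonally on $C(Z,A)=C(Z)\otimes A$. The aim of this section is to prove the following.

\begin{theorem}\label{thm_vanish} Let $G$ be an exact two-dimensional group, $\Gamma\to G$ a homomorphism, and $Z$ a convex $G$-space. If $\kappa\in K_0(A\rtimes_r\Gamma)$ maps to zero in $K_0(C(Z,A)\rtimes_r\Gamma)$, then $\tau(\kappa)=0$.
\end{theorem}

We may replace $A$ by its unitization, and then by a matrix algebra over it with the normalized trace. So we assume that $A$ is unital and that $\kappa=[p]-[p']$, where $p,p'$ are projections in $A\rtimes_r\Gamma$ which are homotopic in $C(Z,A)\rtimes_r\Gamma$.

Let $\DD$ be the closed unit disc. A function or a differential form on $\DD\times Z$ will always be evaluated on sets of the form $\DD\times S$, where $S$ is an affine singular simplex in $Z$. Smoothness and uniform convergence of forms refer to these sets. Forms can be integrated over products of $\DD$ with affine chains, and Stokes' theorem applies.

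\begin{lemma}\label{lem_family} There are a finite set $F\subset\tG$ and maps $u,w\colon\DD\times Z\to\cA$ with the following properties, where $E=1-wu$ and $E'=1-uw$.
\begin{enumerate}[(i)]
\item The values of $u,w,E,E'$ are supported in $F$. These maps are smooth and bounded for $\|\cdot\|_1$.
\item $u(t,y\xi)=y\cdot u(t,\xi)$ and $w(t,y\xi)=y\cdot w(t,\xi)$ for $y\in G$.
\item $\|\pi_0(E)\|\leq1/4$ and $\|\pi_0(E')\|\leq1/4$ everywhere.
\item For $t\in\partial\DD$, the element $u(t,\xi)$ does not depend on $\xi$. Its image under $\pi_0$ is an invertible element $\bar u(t)$ of $A\rtimes_r\Gamma$, and
\begin{equation}\label{eq_winding}
\int_{\partial\DD}\tau(\bar u^{-1}d\bar u)=2\pi i\,\tau(\kappa).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof} The loop $t\mapsto(tp+1-p)(t^{-1}p'+1-p')$ satisfies \eqref{eq_winding}. It extends to a continuous map from $\DD$ to the invertible elements of $C(Z,A)\rtimes_r\Gamma$.

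The algebra $\mathcal{P}\subset C(Z,A)$ generated by $A$ and the continuous affine functions on $Z$ is dense and $\Gamma$-invariant. With a fine smooth partition of unity $(\psi_n)$ on $\DD$, we approximate the extension by a finite sum $\bar u(t)=\sum\psi_n(t)b_n$, with $b_n$ in the algebraic crossed product of $\mathcal{P}$ by $\Gamma$. When the support of $\psi_n$ meets $\partial\DD$, we take $b_n$ with coefficients in $A$. We approximate the inverse by a sum $\bar w(t)$ of the same kind. For good enough approximations, $1-\bar w\bar u$ and $1-\bar u\bar w$ have norm at most $1/4$. Also \eqref{eq_winding} still holds, since its left-hand side is a homotopy invariant of loops of invertible elements.

For $\xi\in Z$ and $f\in C(Z,A)$, put $f^\xi(x)=f(x^{-1}\xi)$. The map $f\mapsto f^\xi$ is a $\Gamma$-equivariant $\ast$-homomorphism to $C_b(G,A)$, so it induces a $\ast$-homomorphism $C(Z,A)\rtimes_r\Gamma\to\cB$. Choose a lift $(g,c_g)\in\tG$ of each $g\in\Gamma$. Define $u(t,\xi)$ and $w(t,\xi)$ by replacing each term $f\cdot g$ of $\bar u(t)$ and $\bar w(t)$ with $f^\xi\cdot(g,c_g)$. Then $\pi_0(u)$ and $\pi_0(w)$ are the images of $\bar u$ and $\bar w$ in $\cB$, which proves (iii). For $f\in\mathcal{P}$, the map $\xi\mapsto f^\xi$ is polynomial on each affine simplex, which gives the smoothness in (i). The other assertions hold by construction.
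\end{proof}

By Lemma \ref{lem_local}, if $\Sigma$ is large enough and $\varepsilon$ is small enough, then
\begin{equation}\label{eq_half}
\|E\|_\ast\leq1/2\quad\text{and}\quad\|E'\|_\ast\leq1/2\quad\text{on $\DD\times Z$.}
\end{equation}
We fix such $\Sigma$ and $\varepsilon$ for now, and use the notation of Section \ref{sec_wind}. Put
\[
w_N=\sum_{k=0}^{N-1}E^kw,\qquad \ell_N=w_N\,du .
\]
Since $Ew=wE'$, we have
\begin{equation}\label{eq_param}
w_Nu=1-E^N,\qquad uw_N=1-E'^N .
\end{equation}
Hence $U=\pi_\alpha(u)$ is invertible for each admissible $\alpha$, and
\begin{equation}\label{eq_inverse}
\|U^{-1}-\pi_\alpha(w_N)\|\leq2^{1-N}\|w\|_1 .
\end{equation}

For a vertex $v$, let $P_v$ be the indicator function of $\{x\in G : xo=v\}$. For an edge $e$, let $\nabla_e$ be the derivation of $\cA$ which multiplies the coefficient of $(g,c)$ by the compactly supported function $x\mapsto i\,(xc)(e)$. We put
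\[
L=U^{-1}dU,\qquad R=dU\,U^{-1},\qquad U_e=\pi_\alpha(\nabla_eu),
\]
and define a $1$-form and a $2$-form on $\DD\times Z$ by
\[
\omega_v=\EE\Tr\bigl(P_v(L+R)\bigr),\qquad \beta_e=\EE\Tr\bigl(U^{-1}U_e\,L^2\bigr).
\]
By \eqref{eq_holder}, \eqref{eq_loops} and \eqref{eq_inverse}, the traces here and their derivatives are uniform limits of trigonometric polynomials in $\theta$. So the expectations make sense and commute with $d$. The form $\omega_v$ vanishes unless $v\in Go$, and $\beta_e$ vanishes for $e$ outside a cofinite set. By Lemma \ref{lem_family}(ii), the action of $y\in G$ on $Z$ pulls back $\omega_{yv}$, $\beta_{ye}$ and $T_{y\sigma}(\ell_N^3)$ to $\omega_v$, $\beta_e$ and $T_\sigma(\ell_N^3)$.

\begin{lemma}\label{lem_descent} For any vertex $v$, edge $e$ and face $\sigma$, respectively, we have
\begin{enumerate}[(i)]
\item $d\omega_v=i\sum_{e'\in X_1}(\partial e')(v)\,\beta_{e'}$,
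\item $d\beta_e=\frac i3\lim_{N\to\infty}\sum_{\sigma'\in X_2}(\partial\sigma')(e)\,T_{\sigma'}(\ell_N^3)$,
\item $\lim_{N\to\infty}d\,T_\sigma(\ell_N^3)=0$.
\end{enumerate}
The sums are finite and the limits are uniform.
\end{lemma}
\begin{proof} The sums are finite because cofinite subcomplexes are locally finite. We use the identities $dL=-L^2$ and $dR=R^2$, and the graded trace property of $\Tr$ and $T_\sigma$ on forms.

(i) For $(g,c)\in\tG$, we have
\[
\sum_{e'}(\partial e')(v)\,(xc)(e')=(\partial(xc))(v)=P_v(xg)-P_v(x).
\]
Hence $\sum_{e'}(\partial e')(v)\,U_{e'}=i(UP_v-P_vU)$. Since $UL^2U^{-1}=R^2$, we obtain
\[
\sum_{e'}(\partial e')(v)\Tr(U^{-1}U_{e'}L^2)=i\Tr\bigl(P_v(L^2-R^2)\bigr)=-i\,d\Tr\bigl(P_v(L+R)\bigr).
\]

(ii) Put $J=U^{-1}U_e$ and $L_e=U^{-1}dU_e-JL$. Then $dJ=L_e+JL-LJ$. Since $d(L^2)=0$ and $\Tr(LJL^2)=\Tr(JL^3)$, we have
\[
d\Tr(JL^2)=\Tr(L_eL^2).
\]
Applying $\nabla_e$ to the first identity in \eqref{eq_param}, we find
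\[
\pi_\alpha(\nabla_e\ell_N)=\pi_\alpha(w_N)\,dU_e-\pi_\alpha(w_N)\,U_eL-\pi_\alpha\bigl(\nabla_e(E^N)\bigr)L .
\]
There is a fixed compact open set $\Omega$ such that $\nabla_ea=1_\Omega\nabla_ea$ for all $a$ supported in $F$. The element $\nabla_e(E^N)$ is a sum of $N$ products, each with one factor $\nabla_eE$ and $N-1$ factors $E$. So \eqref{eq_holder}, \eqref{eq_half} and \eqref{eq_inverse} show that
\[
\tfrac13\Tr\pi_\alpha\bigl(\nabla_e(\ell_N^3)\bigr)=\Tr\pi_\alpha\bigl((\nabla_e\ell_N)\,\ell_N^2\bigr)=\Tr(L_eL^2)+O(N2^{-N}),
\]
uniformly in admissible $\alpha$. It remains to take expectations. By \eqref{eq_loops}, for any $a\in\cA$,
\[
\EE\Tr\pi_\alpha(\nabla_ea)=i\sum_m\varphi(m)\int_G\tau(a_m(x))\,(\partial(xm))(e)\,dx=i\sum_{\sigma'}(\partial\sigma')(e)\,T_{\sigma'}(a).
\]

(iii) Differentiate the first identity in \eqref{eq_param}, multiply by $w_N$ on the right, and use the second identity. This gives
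\[
dw_N=-w_N\,du\,w_N+S_N,\quad\text{where}\quad S_N=dw_N\,E'^N-d(E^N)\,w_N .
\]
So $d\ell_N=-\ell_N^2+S_N\,du$. By Lemma \ref{lem_trace} we have $T_\sigma(\ell_N^4)=0$, and
\[
d\,T_\sigma(\ell_N^3)=3\,T_\sigma(d\ell_N\,\ell_N^2)=3\,T_\sigma(S_N\,du\,\ell_N^2).
\]
Fix a simplex in $Z$, and let $M\geq1$ bound the norms $\|\cdot\|_1$ of $u,w,E,E'$ and of their first partial derivatives over it. Each coefficient of the form $S_N\,du\,\ell_N^2$ is a signed sum of $O(N^4)$ products of these elements. Each product has between $N$ and $4N+3$ factors. At least $N-1$ of the factors are $E$ or $E'$, and at most seven are anything else. Proposition \ref{prop_estimate} with $\eta=1/10$, together with \eqref{eq_half}, bounds the coefficients of $d\,T_\sigma(\ell_N^3)$ by a constant times
\[
N^4\bigl(e^{2N/5}\,2^{-N}+e^{-N}\bigr).
\]
This tends to zero, since $e^{2/5}<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vanish}] Every compact subgroup of $G$ fixes a point of $Z$, so there is a $G$-equivariant map $v\mapsto\xi_v$ from $X_0$ to $Z$. For an edge $e$ from $v$ to $v'$, let $[e]$ be the segment from $\xi_v$ to $\xi_{v'}$. We extend this notation linearly to $1$-chains. Consider the number
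\[
I=\frac1{|G_o|}\int_{\partial\DD\times\{\xi_o\}}\omega_o=\sum_{v\in G\backslash X_0}\frac1{|G_v|}\int_{\DD\times\{\xi_v\}}d\omega_v .
\]

We claim that $I=0$. On $\partial\DD\times Z$, the map $u$ depends on one real variable only. So $\beta_e$ and $T_\sigma(\ell_N^3)$ vanish there, and $\partial\DD$ makes no contribution when we apply Stokes' theorem to these forms. Lemma \ref{lem_descent}(i), Lemma \ref{lem_mass} and Stokes' theorem give
\[
I=i\sum_{e\in G\backslash X_1}\frac1{|G_e|}\int_{\DD\times\partial[e]}\beta_e=i\sum_{e\in G\backslash X_1}\frac1{|G_e|}\int_{\DD\times[e]}d\beta_e .
\]
Lemma \ref{lem_descent}(ii) and Lemma \ref{lem_mass} then give
\[
I=-\frac13\lim_{N\to\infty}\sum_{\sigma\in G\backslash\Sigma}\frac1{|G_\sigma|}\int_{\DD\times[\partial\sigma]}T_\sigma(\ell_N^3).
\]
All these sums range over finitely many orbits, independently of $N$. Since $Z$ is convex, the affine cycle $[\partial\sigma]$ is the boundary of an affine $2$-chain $B_\sigma$. By Stokes' theorem and Lemma \ref{lem_descent}(iii),
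\[
\int_{\DD\times[\partial\sigma]}T_\sigma(\ell_N^3)=\int_{\DD\times B_\sigma}d\,T_\sigma(\ell_N^3)\longrightarrow0 .
\]
This proves the claim.

We now switch off the field. Keeping $u$ and $w$ fixed, let $\Sigma$ increase to $X_2$ and let $\varepsilon$ decrease to $0$. Then \eqref{eq_half} continues to hold, so $I$ stays equal to zero, while $\varphi(m)\to1$ for every $m$. By \eqref{eq_holder} and \eqref{eq_inverse},
\[
\omega_o=\EE\Tr\pi_\alpha\bigl(P_o(w_N\,du+du\,w_N)\bigr)+O(2^{-N}),
\]
with an error bound independent of $\Sigma$ and $\varepsilon$. For fixed $N$, formula \eqref{eq_loops} shows that the expectation converges to the value of the trace at $\alpha=0$. Hence $\omega_o$ converges to $\Tr(P_o(L+R))$ evaluated at $\alpha=0$. On $\partial\DD$ this is $2|G_o|\,\tau(\bar u^{-1}d\bar u)$. By \eqref{eq_winding}, $I$ converges to $4\pi i\,\tau(\kappa)$. Therefore $\tau(\kappa)=0$.
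\end{proof}

\section{The Main Results}\label{sec_main}

We use the description of the $\gamma$-element given by Meyer and Nest \cite{MN06}. Let $\CI$ be the localizing subcategory of the Kasparov category $KK^G$ generated by the algebras induced from compact subgroups. A morphism in $KK^G$ is a \emph{weak equivalence} if its restriction to each compact subgroup is invertible. We need three facts.
\begin{enumerate}[(a)]
\item There is a weak equivalence $\mathsf{D}\in KK^G(\mathsf{P},\mathbb{C})$ with $\mathsf{P}$ in $\CI$, called the Dirac morphism \cite[Section 4]{MN06}.
\item If $f$ is a weak equivalence and $B$ is in $\CI$, then $f\otimes1_B$ is invertible \cite[Section 4]{MN06}.
\item If $G$ acts amenably on a compact metrizable space $Z$, then $C(Z)$ is in $\CI$. This is Tu's theorem \cite{Tu99}; see \cite[Sections 7 and 8]{MN06}.
\end{enumerate}
The group $G$ has a $\gamma$-element if there is $\eta\in KK^G(\mathbb{C},\mathsf{P})$ with $\eta\circ\mathsf{D}=1_{\mathsf{P}}$. In this case $\eta$ is unique and $\gamma=\mathsf{D}\circ\eta$. This agrees with Kasparov's $\gamma$-element whenever the latter exists \cite[Section 8]{MN06}, and then also with the $(\gamma)$-element of \cite{Nis19} if $\underline{E}G$ has a co-compact model. The next lemma is a form of Higson's argument \cite{Hig00}.

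\begin{lemma}\label{lem_gamma} Let $G$ be exact. Then $G$ has a $\gamma$-element, and there is a convex $G$-space $Z$ such that the unital inclusion $j\colon\mathbb{C}\to C(Z)$ satisfies $j\circ\gamma=j$ in $KK^G(\mathbb{C},C(Z))$.
\end{lemma}
\begin{proof} Let $Z$ be the space of probability measures on an amenable compact metrizable $G$-space. Integrating the functions $\zeta^2$ of \eqref{eq_amen} against these measures, we see that $Z$ is again amenable. For each compact subgroup, $Z$ contracts equivariantly to a fixed point, so $j$ is a weak equivalence. By (a), (b) and (c), both factors in
\[
j\circ\mathsf{D}=(\mathsf{D}\otimes1_{C(Z)})\circ(1_{\mathsf{P}}\otimes j)
\]
are invertible. Put $\eta=(j\circ\mathsf{D})^{-1}\circ j$. Then $\eta\circ\mathsf{D}=1_{\mathsf{P}}$ and $j\circ\mathsf{D}\circ\eta=j$.
\end{proof}

Given a homomorphism $\Gamma\to G$, the element $\gamma$ acts on $K_\ast(A\rtimes_r\Gamma)$ by restriction to $\Gamma$, tensor product with $A$, and descent. Recall that $\Gamma$ is any countable group and that $A$ is any separable $\Gamma$-$C^\ast$-algebra with an invariant tracial state $\tau$.

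\begin{theorem}\label{thm_gamma} Let $G$ be an exact two-dimensional group, with $\gamma$-element $\gamma$, and let $\Gamma\to G$ be a homomorphism. Then $\tau(\gamma\cdot\kappa)=\tau(\kappa)$ for all $\kappa\in K_0(A\rtimes_r\Gamma)$.
\end{theorem}
\begin{proof} By Lemma \ref{lem_gamma}, the class $\kappa-\gamma\cdot\kappa$ maps to zero in $K_0(C(Z,A)\rtimes_r\Gamma)$. Its trace vanishes by Theorem \ref{thm_vanish}.
\end{proof}

\begin{theorem}\label{thm_range} Let $G=G_1\times\dots\times G_n$ be a product of exact two-dimensional groups, and let $\Gamma\to G$ be a homomorphism. Suppose that the preimage in $\Gamma$ of every compact open subgroup of $G$ satisfies the Baum--Connes conjecture with coefficients. Then
\[
\tau\bigl(K_0(A\rtimes_r\Gamma)\bigr)=\tau\bigl(\im\mu^\Gamma_A\bigr)
\]
for any $A$ and $\tau$. In particular, this holds for every discrete subgroup $\Gamma$ of $G$.
\end{theorem}
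\begin{proof} Let $\gamma_i$ be the $\gamma$-element of $G_i$, and let $\mathsf{P}_i$ be the source of its Dirac morphism. Applying Theorem \ref{thm_gamma} to each factor in turn, we get $\tau(\kappa)=\tau(\gamma_1\cdots\gamma_n\cdot\kappa)$. It remains to see that $\gamma_1\cdots\gamma_n\cdot\kappa$ is in the image of $\mu^\Gamma_A$. In $KK^\Gamma$, the product $\gamma_1\cdots\gamma_n$ factors through $\mathsf{P}=\mathsf{P}_1\otimes\dots\otimes\mathsf{P}_n$. By naturality, it suffices to show that $\mu^\Gamma_{A\otimes\mathsf{P}}$ is an isomorphism.

The $\Gamma$-$C^\ast$-algebras for which the assembly map is an isomorphism form a localizing subcategory \cite{MN06}. Restriction and tensor products preserve exact triangles and direct sums, and every compact subgroup of $G_i$ lies in a compact open one. So we may replace each $\mathsf{P}_i$ by an algebra induced from a compact open subgroup $K_i$. Then $A\otimes\mathsf{P}$ is a $\Gamma$-$C^\ast$-algebra over the discrete set $G/K$, where $K=\prod K_i$. It is therefore a direct sum, over the $\Gamma$-orbits in $G/K$, of algebras induced from stabilizers. These stabilizers are preimages of compact open subgroups. The hypothesis and the induction theorem for the assembly map \cite{CE01} complete the proof. If $\Gamma$ is a discrete subgroup of $G$, the preimages are finite, so the hypothesis holds.
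\end{proof}

\begin{corollary}\label{cor_KK} Let $\Gamma$ be a countable exact group of cohomological dimension at most two. Then $\tau(K_0(C^\ast_r(\Gamma)))=\mathbb{Z}$, and the only idempotents in $C^\ast_r(\Gamma)$ are $0$ and $1$.
\end{corollary}
\begin{proof} The group $\Gamma$ is torsion-free and two-dimensional. The first claim follows from Theorem \ref{thm_range} with $G=\Gamma$, and from \cite[Theorem 0.3]{Luc02}. An idempotent is similar to a projection $p$, and $\tau(p)$ must be $0$ or $1$. Since $\tau$ is faithful, $p$ is $0$ or $1$.
\end{proof}

\section{Extensions and Linear Groups}

\begin{corollary}\label{cor_ext} Let $N$ be an a-T-menable normal subgroup of a countable group $\Gamma$. Suppose that either
\begin{enumerate}[(i)]
\item $\Gamma/N$ is exact and two-dimensional, or
\item $\Gamma/N$ embeds in $GL_3(k)$ for a global function field $k$.
\end{enumerate}
Then \eqref{eq_range} holds for any $A$ and $\tau$. In particular, $\tau(K_0(C^\ast_r(\Gamma)))\subset\Lambda^\Gamma$, and the Kadison--Kaplansky conjecture holds for $\Gamma$ if $\Gamma$ is torsion-free.
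\end{corollary}
\begin{proof} An extension with a-T-menable kernel and amenable quotient is a-T-menable \cite[Chapter 6]{CCJJV01}, so it satisfies the Baum--Connes conjecture with coefficients \cite{HK01}. In case (i), we can therefore apply Theorem \ref{thm_range} with $G=\Gamma/N$.

In case (ii), we may assume that $\Gamma$ is finitely generated, by continuity of $K$-theory and naturality of the assembly map for subgroups. Then $\Gamma/N\subset GL_3(\mathcal{O}_S)$ for a finite non-empty set $S$ of places of $k$. The ring $\mathcal{O}_S$ is discrete in $\prod_{v\in S}k_v$. Using the adjoint representation, we see that the image of $\Gamma$ in
\[
G=\prod_{v\in S}PGL_3(k_v)
\]
is discrete. So the preimage in $\Gamma/N$ of a compact open subgroup of $G$ contains a group of scalar matrices with finite index, and is amenable. Theorem \ref{thm_range} applies again. The last assertions follow from \cite[Theorem 0.3]{Luc02} as before.
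\end{proof}

\begin{example} Let $Q$ be a torsion-free co-compact lattice in $SL_3(\mathbb{Q}_p)$. It has strong property (T) \cite{Laf08}. By Theorem \ref{thm_range}, for any action of $Q$ on a compact metrizable space $W$ with an invariant probability measure, the trace of each projection over $C(W)\rtimes_rQ$ is the trace of an index class. By Corollary \ref{cor_ext}, the Kadison--Kaplansky conjecture holds for every semidirect product $N\rtimes Q$ with $N$ countable, torsion-free and a-T-menable. An example is the wreath product $F_2\wr Q$. It contains amenable subgroups of exponential growth, so it does not have the rapid decay property on which the proof for $Q$ in \cite{Laf02} relies.
\end{example}

\begin{remark}\label{rem_sharp} Exactness is needed in Corollary \ref{cor_ext}(i), and hence in Theorem \ref{thm_range}. Building on \cite{OAI26a}, Yu \cite{Yu26} constructs projections of irrational trace in $C^\ast_r(V\rtimes Q)$, where $V$ is abelian and $Q$ is a graphical small cancellation group containing an expander. His labelling satisfies the graphical $C(6)$ condition, so $Q$ has an aspherical presentation \cite{Gru15} and is two-dimensional.
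\end{remark}

\begin{remark} The dimension hypothesis was used through the injectivity of $\partial\colon C_2\to C_1$. This makes fillings unique, and it allows the fluxes through different faces to be independent. In higher dimensions the flux must be a cocycle, and we have no substitute for \eqref{eq_arealaw}. We do not know whether Theorem \ref{thm_gamma} holds for $G=SL_4(\mathbb{Q}_p)$.
\end{remark}

\end{document}
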